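# Lang covers of local models and the test function conjecture at pro-$p$ Iwahori level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the divisor conjecture of Pappas and Rapoport for all local models. We prove their conjecture on integral models with $\Gamma_1(p)$-type level whenever the parahoric model and its local model diagram exist. We deduce the nearby-cycles form of the Haines–Kottwitz test function conjecture at pro-$p$ Iwahori level, for every group that is quasi-split over the relevant unramified field.

## 1. Results

Let $p$ be any prime and $k=\overline{\mathbb F}_p$. Let $G$ be a connected reductive group over $\mathbb Q_p$, $\mathcal G$ a parahoric model, and $\mu$ a minuscule conjugacy class with reflex field $E$. Let $M/O_E$ be the local model.

Let $\mathbb T$ be the $\mathbb Z_p$-torus lifting the maximal torus quotient $\mathrm{pr}:\mathcal G_{\mathbb F_p}\to\mathbb T_{\mathbb F_p}$. The Frobenius endomorphism $\mathrm{Fr}$ lifts to $\mathbb T$. The Lang isogeny $L(t)=\mathrm{Fr}(t)t^{-1}$ is finite étale with kernel $\mathbb T(\mathbb F_p)$. Put $K=\mathcal G(\mathbb Z_p)$ and $K_1=\ker(K\to\mathbb T(\mathbb F_p))$.

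A **$\mathbb T$-divisor** on a flat $\mathbb Z_p$-scheme is a $\mathbb T$-torsor $P$ with an equivariant map $\delta:P[1/p]\to\mathbb T$. Its local equations are the elements $\delta(\epsilon)$, for local sections $\epsilon$ of $P$. Each character of $\mathbb T$ turns it into a Cartier divisor supported on the special fibre, and these divisors determine it up to unique isomorphism.

Over $\breve{\mathbb Q}_p$, choose a maximal split torus $S$ whose apartment contains the facet of $\mathcal G$. Let $T$ be its centralizer and $W_0$ the relative Weyl group. Take $\mu\in X_*(T)$ dominant for a Borel subgroup defined over $\breve{\mathbb Q}_p$. The components of $M_k$ are the Schubert varieties $Z_\lambda$ of the translations $\lambda\in W_0\mu$.

For $\chi\in X^*(\mathbb T)\subset X^*(S)$, let $\langle\lambda,\chi\rangle$ be the value of $\chi$ on the inertia average of $\lambda$. Summing over distinct components, put
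$$D_\chi=\sum e(E/\mathbb Q_p)\,\langle\lambda,\chi\rangle\, Z_\lambda .$$

**Theorem A (divisor conjecture).** *Every $D_\chi$ is Cartier. There is a unique $\mathbb T$-divisor $(P,\delta)$ on $M$ with these divisors. It is $\mathcal G$-equivariant, with $\delta$ invariant.*

Our $P$ is denoted $\mathrm P^{(-1)}_{\mathcal G,\mu}$ in [PR26].

Now let $(G,\mu)$ come from a Shimura datum whose centre has equal $\mathbb Q$-rank and $\mathbb R$-rank, and take the prime-to-$p$ level sufficiently small. We assume that the parahoric objects, in terms of which the conjecture of [PR26] is stated, exist:

**(H)** $\mathrm{Sh}_K$ has a canonical integral model $\mathcal S/O_E$ and a scheme-theoretic local model diagram $\mathcal S\leftarrow\widetilde{\mathcal S}\xrightarrow{m}M$, in the sense of [PR24, §4.2 and Def. 4.9.1].

For instance, (H) holds in Hodge type for $p>2$ under the hypotheses of [DHKZ, Thm. II], which builds on [KPZ]. The $\mathbb T$-divisor $m^*P$ descends to a $\mathbb T$-divisor $P_{\mathcal S}$ on $\mathcal S$.

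Let $\Sigma\subset X^*(\mathbb T)$ be a finitely generated, saturated, $\mathrm{Gal}(\breve E/E)$-stable monoid that generates $X^*(\mathbb T)$, with $D_\chi\ge0$ for all $\chi\in\Sigma$. Let $Y\supset\mathbb T$ be its affine toric scheme and $\widetilde Y$ the normalization of $Y$ in $L$. Then $\delta$ extends to $P\to Y$. The root stack of [PR26] is
$$\mathfrak M^{\sqrt\Sigma}=\mathfrak M\times_{[Y/\mathbb T]}[\widetilde Y/\mathbb T],\qquad \mathfrak M=[\mathcal G\backslash M].$$

**Theorem B (Pappas–Rapoport conjecture).** *Assume (H).*

1. *Étale locally on $\mathcal S$, the $\mathbb T(\mathbb F_p)$-torsor $\mathrm{Sh}_{K_1}\to\mathrm{Sh}_K$ is $L^{-1}(\delta(\epsilon))$ for a section $\epsilon$ of $P_{\mathcal S}$.*
2. *For every $\Sigma$, this torsor extends to a finite $\mathcal S$-scheme $\mathcal S_{1,\Sigma}$ with $\mathbb T(\mathbb F_p)$-action and quotient $\mathcal S$, compatibly with prime-to-$p$ Hecke operators, such that*
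$$[\mathcal S_{1,\Sigma}/\mathbb T(\mathbb F_p)]\cong\mathcal S\times_{\mathfrak M}\mathfrak M^{\sqrt\Sigma}.$$

For the third theorem let $\mathcal G$ be Iwahori, so that $K_1$ is pro-$p$ Iwahori. Let $\mathbb F_q$, with $q=p^r$, contain the residue field of $E$. Put $F=W(\mathbb F_q)[1/p]$, with Frobenius $\sigma$, and suppose $G_F$ is quasi-split. Let $I^+\subset I=\mathcal G(O_F)$ be the pro-$p$ radical, and give $I$ volume $1$. Put $d=\dim M_E$, and fix $\ell\ne p$ and $q^{1/2}\in\overline{\mathbb Q}_\ell$.

Let $f_{\pm\mu}$ be the central element of $\mathcal H(G(F),I^+)$ that acts on the $I^+$-invariants of each normalized depth-zero principal series $i(\omega)$ by
$$q^{d/2}\,\mathrm{tr}\big(\mathrm{Frob}_q\mid (r_{\pm\mu}\circ\varphi_\omega|_{W_{EF}})^{\text{inertia}}\big).$$
Here $\varphi_\omega$ is the Langlands parameter of $\omega$, and geometric Frobenius elements $\mathrm{Frob}_q$ correspond to uniformizers. The function $f_{-\mu}$ is the test function predicted in [Hai, §6].

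A point $x\in\mathcal S(\mathbb F_q)$ has a crystalline Frobenius $b_x\in G(F)$, defined up to $\sigma$-conjugation by $I$.

**Theorem C (test function).** *Assume (H), with $\mathcal G$ Iwahori and $G_F$ quasi-split. Let $\mathcal S_1\to\mathcal S$ be any finite model of $\mathrm{Sh}_{K_1}\to \mathrm{Sh}_K$. For every $x\in\mathcal S(\mathbb F_q)$,*
$$\sum_{x'\in\mathcal S_1(\mathbb F_q),\ x'\mapsto x}\mathrm{tr}^{ss}\big(\mathrm{Frob}_q\mid (R\Psi\overline{\mathbb Q}_\ell)_{x'}\big)=\int_I f_{-\mu}\big(h^{-1}b_x\sigma(h)\big)\,dh .$$

### Previous results and what is new

Models at $\Gamma_1(p)$-level were built from Oort–Tate–Raynaud theory in particular PEL cases, by Pappas, Harris–Taylor, Haines–Rapoport [HRa], Shadrach [Sha] and Liu [Liu], among others.

Pappas and Rapoport [PR26] conjectured Theorems A and B(2). They proved A when $G$ is tamely ramified and $p\nmid|\pi_1(G_{\rm der})|$. They proved B(2) for tame PEL data at Iwahori level, with $p\neq2$ and a further condition (S). We remove all these restrictions.

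The test function conjecture for parahoric local models is known [HN, PZ, HRi, AGLR]. At pro-$p$ Iwahori level, the known cases are the Drinfeld case [HRa] and the groups $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$ [HLS, Li]; see also [Mar]. Related twisted central sheaves on local Hecke stacks appear in [Fu]. Theorem C allows every Dynkin type and arbitrary ramification.

We do not treat non-quasi-split $G_F$ in Theorem C, the counting of $\mathcal S(\mathbb F_q)$, or local Shimura varieties.

### The idea

Shadrach [Sha, §3.3] observed that an Oort–Tate parameter and a determinant on the local model have the same divisor on a normal scheme. They therefore agree up to a unit, and the level cover is obtained by extracting roots of the determinant.

We replace the Oort–Tate parameter by the Frobenius of the shtuka, reduced modulo $p$ and pushed out to $\mathbb T$. This lives only on tilts of perfectoid rings. We show that a $p$-power of its leading term descends to the scheme (Proposition 3), after which Shadrach's comparison applies. Keeping track of the leading coefficient gives the Frobenius traces.

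## 2. Inputs

Put $C=\mathbb C_p$, $v(p)=1$ and $A_{\inf}=W(O_C^\flat)$. Let $O$ denote the ring of integers of $\breve E$ or of a finite unramified extension of $E$.

Perfectoid rings $B$ are integral and $p$-complete; perfect $\mathbb F_p$-algebras are included. We write $\xi$ for a generator of $\ker(W(B^\flat)\to B)$ and for its image in $B^\flat$. Then $B^\flat/\xi=B/p$, and $\xi^\sharp$ is a unit multiple of $p$.

**(I1) Local models** [AGLR, Thm. 1.2, the discussion following it, and §§4, 6, 7], [GL]. The scheme $M$ is normal, flat and projective with reduced special fibre, and $M^\diamondsuit\subset\mathrm{Gr}_{\mathcal G}$. Its generic fibre is the flag variety formed by the orbit of $\mu(\xi)$. Its perfected special fibre is the admissible locus in the Witt vector affine flag variety.

The local model is functorial in $(\mathcal G,\mu)$. It commutes with unramified base change and is unchanged by central extensions that preserve the reflex field. For a Weil restriction of a split group with simply connected derived group, it is the local model of Levin [Lev, FHLR].

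**(I2) Algebraization** [Güt]. For a perfectoid ring $B$, finite projective $W(B^\flat)$-modules are equivalent, as an exact tensor category, to compatible families of vector bundles on $\mathcal Y_{[0,\infty)}(S')$ for perfectoid spaces $S'\to\mathrm{Spd}\,B$. The same therefore holds for $\mathcal G$-torsors, and for isomorphisms with poles of bounded order along $\xi$.

Thus a $B$-point of $M$ gives a $\mathcal G$-torsor on $W(B^\flat)$, trivialized after inverting $\xi$. In particular, each $z\in M(O_C)$ is **represented** by some $g\in\mathcal G(A_{\inf}[1/\xi])$, meaning that its generic point is $g\,G(B_{\rm dR}^+)$. Since $A_{\inf}[1/\xi]\cap B^+_{\rm dR}=A_{\inf}$, this condition determines $g\,\mathcal G(A_{\inf})$. The image $\bar g\in G(\breve{\mathbb Q}_p)$ under $A_{\inf}\to W(k)$ represents the reduction $\bar z$. We write $\mathrm{pr}(g)\in\mathbb T(C^\flat)$ for the image of $g\bmod p$.

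**(I3) The content of (H)** [PR24, §§2.5, 4.2, 4.9]. The scheme $\mathcal S$ is normal, flat and of finite type. It carries a $\mathcal G$-shtuka compatible with prime-to-$p$ Hecke operators. By (I2), a $B$-point of $\mathcal S$ gives a $\mathcal G$-torsor $\mathcal P_B$ on $W(B^\flat)$ with an isomorphism $\Phi:\varphi^*\mathcal P_B[1/\xi]\to\mathcal P_B[1/\xi]$. On the generic fibre, the $\Phi$-invariant sections of $\mathcal P\bmod p$ form the $\mathcal G(\mathbb F_p)$-torsor of level structures.

The $\mathcal G$-torsor $\widetilde{\mathcal S}$ parametrizes trivializations of $\varphi^*\mathcal P\bmod\xi$, and $m$ is smooth and equivariant. If $e$ is a section of $\mathcal P_B$ and $\Phi(\varphi^*e)=eb$, then $m(\varphi^*e\bmod\xi)$ is the point given by $b^{-1}$. This fixes our sign convention. For $B=\mathbb F_q$ it defines $b_x$.

**Lemma 1.** *Let $A$ be a normal noetherian flat $O$-algebra, with $A/p$ of finite type over $O$ and $p$ in the Jacobson radical. Let $s\in A[1/p]^\times$.*

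*(a) Every $k$-point lifts to an $O_C$-point. If the reduction of an $O_C$-point $z$ lies on exactly one component $Z$ of $V(p)$, then $v(s(z))=\mathrm{ord}_Z(s)/\mathrm{ord}_Z(p)$.*

*(b) If $s(z)\in1+\mathfrak m_C$ for all $O_C$-points $z$, then $s\in1+\sqrt{pA}$.*

*Proof.* Cut the completed local ring by a system of parameters of its special fibre. The result is finite over $O$ and has dimension one, which gives the lift. By normality, $s^{\mathrm{ord}_Z p}p^{-\mathrm{ord}_Z s}$ is a unit at $\bar z$. This proves (a).

In (b), part (a) shows that $s$ has trivial divisor, so $s\in A^\times$. It equals $1$ at every $k$-point, hence on the reduced special fibre. ∎

Next let $F$ be $\breve{\mathbb Q}_p$, or a finite unramified extension of $\mathbb Q_p$ over which $G$ is quasi-split. Let $T$ be the centralizer of a maximal $F$-split torus whose apartment contains the facet. Each $\lambda\in X_*(T)$ in the class $\mu$ gives a $T$-fixed point $\lambda(\xi)$ of the flag variety. Let $z_\lambda\in M(O_C)$ be its extension.

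Suppose $\lambda$ is defined over a finite totally ramified extension $E_\lambda/F$ containing $E$, with uniformizer $\varpi$. Then $\mathrm{Nm}_\lambda=N_{E_\lambda/F}\circ\lambda$ extends, through the connected Néron model of $T$, to
$$\mathrm{Res}_{O_{E_\lambda}/O_F}\mathbb G_m\to\mathcal G_{O_F}.$$
The induced map on torus quotients of special fibres lifts to a cocharacter $\bar\lambda:\mathbb G_m\to\mathbb T_{O_F}$.

**Lemma 2.** *The point $z_\lambda$ is represented by an element $g$ with*
$$\bar g=\mathrm{Nm}_\lambda(\varpi),\qquad \mathrm{pr}(g)=\bar\lambda(-\varpi^\flat).$$
*Moreover $v(\chi(\bar\lambda(\varpi)))=\langle\lambda,\chi\rangle$ for all $\chi\in X^*(\mathbb T)$.*

*Proof.* The element $\varpi-[\varpi^\flat]$ of $O_{E_\lambda}\otimes_{O_F}A_{\inf}$ has norm a generator of $(\xi)$. In $O_{E_\lambda}\otimes_{O_F}B^+_{\rm dR}=\prod B^+_{\rm dR}$, it is a uniformizer at the given embedding and a unit at the others. So $g=\mathrm{Nm}_\lambda(\varpi-[\varpi^\flat])$ lies in $\lambda(\xi)T(B_{\rm dR}^+)$. Its two reductions are as stated.

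The last claim holds because $\mathrm{Nm}_\lambda|_{\mathbb G_m}$ is $[E_\lambda:F]$ times the inertia average of $\lambda$. ∎

Each $\lambda\in W_0\mu$ is defined over $\breve E$. By Lemma 2, $\bar z_\lambda$ lies in the open orbit of $Z_\lambda$, and hence on no other component.

## 3. Proof of Theorem A

Work over $F=\breve{\mathbb Q}_p$, with absolute Galois group $\Gamma$, and fix $\chi$. Since $M_k$ is reduced, Lemma 1(a) reduces the Cartier property to the following claim.

$(*)$ *There is a Cartier divisor on $M_{O_{\breve E}}$, supported on $M_k$, whose local equation has valuation $\langle\lambda,\chi\rangle$ at $z_\lambda$ for each $\lambda\in W_0\mu$.*

As in [AGLR], we map $G$ to a Weil restriction of a split group. The main point is that $\chi$ extends integrally along this map.

**Step 1: we may assume $G_{\rm der}$ is simply connected.** Take a $z$-extension with kernel an induced torus $Z$. Since $H^1(\breve E,X_*(Z))=0$, the cocharacter $\mu$ has a lift defined over $\breve E$. By (I1), the local model and the claim $(*)$ are unchanged.

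**Step 2: extending $\chi$.** Let $V\subset X_*(S)_{\mathbb R}$ be the direction space of the facet. It is the common kernel of the roots of the reductive quotient of $\mathcal G_k$. Let $G_V$ be the Levi subgroup centralizing $V$, and $R^\vee\subset X_*(T)$ its coroot lattice.

The space $(R^\vee)^\Gamma_{\mathbb R}$ meets $V$ trivially. It contains the coroots of the reductive quotient, which span a complement of $V$. It is therefore spanned by these coroots, so $\chi$ vanishes on it.

The simple coroots of $G_V$ form a $\Gamma$-stable basis of $R^\vee$, so $H^1(\Gamma,R^\vee)=0$. Thus $\chi$ is an integral linear form on
$$X_*(T)^\Gamma/(R^\vee)^\Gamma=(X_*(T)/R^\vee)^\Gamma .$$
By Step 1, $X_*(T)/R^\vee$ is torsion free, so its invariants form a direct summand. Hence $\chi$ extends to a character $\chi'\in X^*(T)$ that vanishes on $R^\vee$.

**Step 3: a map of local models.** Let $F'/F$ be a finite Galois extension splitting $G$. The building of $G$ over $F$ embeds equivariantly in the building over $F'$, and the apartment of $S$ maps affinely into that of $T$ [BT, 4.2.24].

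Choose a point $x$ of the facet that avoids all $F'$-walls not containing the facet. The roots of the reductive quotient at $x$ over $F'$ vanish on $V$. Hence $\chi'$ kills their coroots.

Let $\mathcal G'$ be the parahoric model of $\mathrm{Res}_{F'/F}G_{F'}$ at $x$. The group $\mathcal G(O_F)$ fixes $x$ and has trivial Kottwitz invariant, so it maps into $\mathcal G'(O_F)$. By [BT, 1.7.6] we get a homomorphism $\mathcal G\to\mathcal G'$. The image $\mu'$ of $\mu$ is minuscule. So (I1) gives a morphism $M\to M_{\mathcal G',\mu'}$ over $O_{\breve E}$.

**Step 4: the divisor.** We recall Levin's description of the target. Let $\mathrm{Eis}(u)=\prod_j(u-\varpi_j)$ be the minimal polynomial of a uniformizer of $F'$. Let $H$ be the Pappas–Zhu group scheme over $O_F[u]$ attached to the split group $G_{F'}$ and the point $x$ [PZ]. It is smooth and affine with connected fibres, and contains the split torus with cocharacter group $X_*(T)$. Over $F[[u]]$ it is the parahoric at $x$.

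The scheme $M_{\mathcal G',\mu'}$ lies in the moduli space of $H$-torsors on the $u$-line that are trivialized where $\mathrm{Eis}(u)$ is invertible.

Put $H_0=H|_{u=0}$. By Step 3, $\chi'$ extends to a character of $H_{0,F}$. Since $H_0$ is smooth with connected special fibre, this character is a power of $p$ times a unit on $H_0$. Evaluation at the identity shows that the exponent is zero. So $\chi'$ is a character of $H_0$.

Restrict the universal torsor to $u=0$ and push it out by $\chi'$. Since $\mathrm{Eis}(0)\in pO_F^\times$, we obtain a line bundle trivialized on the generic fibre. Pulling back gives a Cartier divisor on $M_{O_{\breve E}}$ supported on $M_k$.

The point $z_\lambda$ maps to the point given by $\prod_j\lambda_j(u-\varpi_j)$, where the $\lambda_j$ are the translates of $\lambda$ by $\mathrm{Gal}(F'/F)$. Indeed, the two agree on the generic fibre. The local equation at $z_\lambda$ is therefore $\prod_j\chi'(\lambda_j(-\varpi_j))$, which has valuation $\langle\lambda,\chi\rangle$. This proves $(*)$.

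Finally, $\chi\mapsto D_\chi$ is additive. It is independent of $S$, since all choices are conjugate under $\mathcal G(\breve{\mathbb Z}_p)$. It is therefore Galois equivariant and defines a $\mathbb T$-divisor over $O_E$. The connected group $\mathcal G_k$ preserves each $Z_\lambda$, so the two pullbacks to the normal scheme $\mathcal G\times M$ agree. A $\mathbb T$-divisor has no nontrivial automorphisms, so the cocycle condition holds. ∎

## 4. Untilting divisors

For a $p$-torsion-free $\mathbb Z_p$-algebra $B$, put
$$\mathbb T^1(B)=\ker\big(\mathbb T(B)\to\mathbb T((B/p)_{\rm red})\big),\qquad \Lambda(B)=\mathbb T(B[1/p])/\mathbb T^1(B).$$
If $B$ is $p$-henselian, every isogeny $\mathbb T\to\mathbb T$ of degree prime to $p$ is bijective on $\mathbb T^1(B)$. This applies to $L$.

Suppose $B$ is perfectoid and contains an unramified extension of $\mathbb Z_p$ splitting $\mathbb T$. Applying $\sharp$ to coordinates gives a homomorphism $\mathbb T(B^\flat[1/\xi])\to\mathbb T(B[1/p])$. It is independent of the splitting, is functorial in $B$, and commutes with $L$.

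Let $X$ be normal, flat and of finite type over $O$, with perfected special fibre $X_0$. A **tilted divisor** $N$ on $X$ assigns to each perfectoid $B$ over $X$ a $\mathbb T$-torsor $N_B$ on $B^\flat$ and an equivariant map $\delta^\flat:N_B[1/\xi]\to\mathbb T$, compatibly with base change. Taking $B$ perfect gives a torsor $N_0$ on $X_0$.

Let $z\in X(O_C)$, and let $P$ be a $\mathbb T$-divisor on $X$. Lift a point of $P_{\bar z}(k)$ along $z$ and apply $\delta$. Likewise, lift a point of $N_{0,\bar z}(k)$ and apply $\sharp\circ\delta^\flat$. This defines $\mathbb T(k)$-equivariant injections
$$\mathrm{lt}_z:P_{\bar z}(k)\to\Lambda(O_C),\qquad \mathrm{lt}^\flat_z:N_{0,\bar z}(k)\to\Lambda(O_C).$$
Each has a constant valuation in $X_*(\mathbb T)_{\mathbb Q}$, written $v_z(P)$ and $v_z(N)$.

We say that $P$ **untilts** $N$ if there is an isomorphism $\iota:P|_{X_0}\to N_0$ with $\mathrm{lt}_z=\mathrm{lt}_z^\flat\circ\iota$ for all $z$. By Lemma 1, the pair $(P,\iota)$ is then unique up to unique isomorphism.

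**Proposition 3.** *Let $N$ be a tilted divisor on $X$.*

*(a) For some $n$, the pushout $N^{p^n}$ along $t\mapsto t^{p^n}$ has an untilt.*

*(b) Let $P$ be a $\mathbb T$-divisor. Suppose that for each component $Z$ of $X_k$ there is a point $z$, with $\bar z$ on $Z$ and on no other component, such that $v_z(P)=v_z(N)$. Then $P$ untilts $N$.*

*Proof.* (a) By uniqueness and quasi-compactness, we may work étale locally. So let $X$ be affine and let $n_0$ be a section of $N_0$. Let $A$ be the henselization of $\mathcal O(X)$ along $p$. A local equation over $A$ spreads to an étale neighbourhood of the special fibre, so it suffices to work over $A$. Treating its factors separately, we assume $A$ is a normal domain.

Let $A^+$ be its absolute integral closure and $\Pi=\mathrm{Aut}(A^+/A)$. The $p$-adic completion $B$ of $A^+$ is perfectoid [BIM, Ex. 3.8]. We claim that
$$\Lambda(A^+)\xrightarrow{\ \sim\ }\Lambda(B).\tag{1}$$
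The torus splits over $A^+$, so we may take $\mathbb T=\mathbb G_m$. Injectivity follows from $A^+/p^j=B/p^j$ for all $j$. For surjectivity, approximate a unit of $B[1/p]$ and its inverse by elements of $A^+[1/p]$. Their product lies in $1+pA^+$, which consists of units because $A^+$ is $p$-henselian.

The ring $B^\flat$ is henselian along $\sqrt{(\xi)}$, so $n_0$ lifts to a section $\tilde n$ of $N_B$. The class of $\delta^\flat(\tilde n)^\sharp$ in $\Lambda(B)$ does not depend on the lift. It is therefore $\Pi$-invariant.

By (1), this class is represented by some $s\in\mathbb T(A'[1/p])$, where $A'$ is the normalization of $A$ in a finite Galois extension with group $\Delta$. Then $\gamma\mapsto\gamma(s)/s$ is a cocycle with values in $\mathbb T^1(A')$. Integers prime to $p$ act bijectively on this group, so $H^1(\Delta,\mathbb T^1(A'))$ is killed by some $p^n$. Consequently
$$s^{p^n}\equiv s_0 \pmod{\mathbb T^1(A')}\qquad\text{for some } s_0\in\mathbb T(A[1/p]).$$
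Every $O_C$-point of $A$ extends to $A^+$, and then to $B$. So the trivial torsor with local equation $s_0$, together with $\iota(1)=n_0^{p^n}$, untilts $N^{p^n}$.

(b) By Lemma 1(a), $P^{p^n}$ and the untilt of $N^{p^n}$ have the same multiplicities. By normality they are isomorphic. Pushout along $t\mapsto t^{p^n}$ is an equivalence on $\mathbb T$-torsors over the perfect scheme $X_0$, so we obtain an isomorphism $\iota:P|_{X_0}\to N_0$. The identity $\mathrm{lt}_z=\mathrm{lt}^\flat_z\circ\iota$ holds after taking $p^n$-th powers. It then holds as stated, because $\Lambda(O_C)$ has no $p$-torsion. ∎

We apply this to $M$. Reduce the universal $\mathcal G$-torsor modulo $p$ and push it out along $\mathrm{pr}$. Its trivialization away from $\xi$ makes the result a tilted divisor $N^M$. The torsor $N^M_0$ is the natural $\mathbb T$-torsor on the affine flag variety, restricted to $M_0$.

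From now on, $P$ is the $\mathbb T$-divisor of Theorem A. By Lemma 2, $P$ and $N^M$ have the same valuation at each $z_\lambda$ with $\lambda\in W_0\mu$. So $P$ untilts $N^M$. Put $\breve K=\mathcal G(\breve{\mathbb Z}_p)$ and $\breve K_1=\ker(\breve K\to\mathbb T(k))$. We obtain a Galois-equivariant identification
$$P(k)=\{g\breve K_1 : g\breve K\in M(k)\}$$
under which
$$\mathrm{lt}_z(\bar g\breve K_1)=\mathrm{pr}(g)^\sharp\quad\text{whenever $g$ represents $z$.}\tag{2}$$

For $h\in\breve K$, the element $hg$ represents $hz$. Since $\delta$ is $\mathcal G$-invariant, (2) shows that the action of $\breve K$ on $P(k)$ is
$$h\cdot(g\breve K_1)=hg\breve K_1\cdot\mathrm{pr}(h)^{-1}.\tag{3}$$

## 5. Proof of Theorem B

Let $Q$ be the torsor $\mathrm{Sh}_{K_1}\to\mathrm{Sh}_K$. For a perfectoid $B$ over $\mathcal S$, let $R_B$ be the pushout of $\mathcal P_B\bmod p$ to $\mathbb T$. Define a tilted divisor on $\mathcal S$ by
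$$N_B=\mathrm{Isom}(\varphi^*R_B,R_B),\qquad n=\Phi\cdot\delta^\flat(n).$$

A section $e$ of $R_B$ gives the section $n_e:\varphi^*e\mapsto e$ of $N_B$. If $\Phi(\varphi^*e)=e\beta$, then $\delta^\flat(n_e)=\beta^{-1}$. Since $\Phi(\varphi^*(ey))=e\beta\,\mathrm{Fr}(y)$, we have
$$ey\text{ is $\Phi$-invariant}\iff L(y)=\delta^\flat(n_e).\tag{4}$$

Let $z\in\mathcal S(O_C)$, and choose a section of $\mathcal P_z$ with Frobenius matrix $b$. By (I3), $b^{-1}$ represents $m(\tilde z)$ for a lift $\tilde z$ of $z$. Then (2) gives $v_z(P_{\mathcal S})=v_z(N)$. By Proposition 3(b), $P_{\mathcal S}$ untilts $N$.

**Proposition 4.** *Let $A$ be the henselization along $p$ of an affine étale $\mathcal S$-scheme. Let $e_0$ be a section of $R$ over its perfected special fibre, and let $\epsilon\in P_{\mathcal S}(A)$ satisfy $\iota(\epsilon)=n_{e_0}$. Then $Q\cong L^{-1}(\delta(\epsilon))$ over $A[1/p]$.*

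*Proof.* We may assume $A$ is a domain. Take $A^+$, $\Pi$ and $B$ as in Proposition 3, and lift $e_0$ to a section $e$ of $R_B$.

The classes of $\delta(\epsilon)$ and $\delta^\flat(n_e)^\sharp$ in $\Lambda(B)$ agree. Indeed, by (1) their ratio comes from a finite normal extension $A'$. It is trivial at every $O_C$-point of $A'$ because $P_{\mathcal S}$ untilts $N$. So Lemma 1(b) applies.

Choose a section of $Q$ over $A^+[1/p]$. The group $\Pi$ acts on it through a character $\kappa:\Pi\to\mathbb T(\mathbb F_p)$, which determines $Q$. By (I3), the section gives a $\Phi$-invariant section $ey$ of $R_B[1/\xi]$ with $\gamma(ey)=ey\,\kappa(\gamma)$.

Both $e$ and $\gamma(e)$ lift $e_0$. Together with (4), this gives the identities
$$\gamma(y^\sharp)=y^\sharp\kappa(\gamma),\qquad L(y^\sharp)=\delta(\epsilon)\qquad\text{in }\Lambda(B)=\Lambda(A^+).$$
Since $L$ is bijective on $\mathbb T^1(A^+)$, the class $y^\sharp$ has a unique representative $y'\in\mathbb T(A^+[1/p])$ with $L(y')=\delta(\epsilon)$. Uniqueness forces $\gamma(y')=y'\kappa(\gamma)$. Thus $L^{-1}(\delta(\epsilon))$ also has character $\kappa$. ∎

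Such pairs $(e_0,\epsilon)$ exist étale locally. First choose $\epsilon$. The map $e\mapsto n_e$ from $R$ to $N$ satisfies $n_{et}=n_eL(t)^{-1}$, so it is a finite étale cover. Hence $\iota(\epsilon)=n_{e_0}$ has a solution $e_0$ on an étale cover of the special fibre, and such covers lift locally to $\mathcal S$. This proves B(1).

For B(2) we construct a Lang root of $P_{\mathcal S}$, following the reduction in [PR26]. For $V$ étale over $\mathcal S$, put
$$P'(V)=\{(\epsilon,\alpha):\ \epsilon\in P_{\mathcal S}(V),\ \ \alpha:L^{-1}(\delta(\epsilon))\xrightarrow{\sim}Q|_{V[1/p]}\}.$$
Let $t\in\mathbb T(V)$ act by $(\epsilon,\alpha)\mapsto(\epsilon L(t),\ y\mapsto\alpha(t^{-1}y))$.

By B(1), the sheaf $P'$ has sections locally. Two choices of $\alpha$ for the same $\epsilon$ differ by a locally constant map $V[1/p]\to\ker L$. Such a map extends uniquely to $V$, because $V$ is normal and flat. Since $L$ is étale and surjective, $P'$ is a $\mathbb T$-torsor, and $P'/\mathbb T(\mathbb F_p)=P_{\mathcal S}$.

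Using $P'\to P_{\mathcal S}\to Y$ and the diagonal action, define
$$\mathcal S_{1,\Sigma}=(P'\times_Y\widetilde Y)/\mathbb T.$$
Let $\mathbb T(\mathbb F_p)$ act through $\widetilde Y$. The map $(\epsilon,\alpha,y)\mapsto\alpha(y)$ identifies the generic fibre with $Q$.

Locally $\mathcal S_{1,\Sigma}$ is $V\times_{\delta(\epsilon),Y}\widetilde Y$, so it is finite over $\mathcal S$. Its quotient by $\mathbb T(\mathbb F_p)$ is $\mathcal S$, because $\widetilde Y/\mathbb T(\mathbb F_p)=Y$ and the order of the group is invertible. Moreover
$$[\mathcal S_{1,\Sigma}/\mathbb T(\mathbb F_p)]=[(P_{\mathcal S}\times_Y\widetilde Y)/\mathbb T]=\mathcal S\times_{[Y/\mathbb T]}[\widetilde Y/\mathbb T],$$
where $\mathbb T$ acts on $P_{\mathcal S}$ through $L$. This is the required isomorphism of stacks.

Finally, $P_{\mathcal S}$ is the untilt of $N$, so it is determined by the shtuka. The whole construction therefore commutes with change of prime-to-$p$ level and with Hecke operators. ∎

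## 6. Proof of Theorem C

Work over $O=O_{EF}$, with $T\subset G_F$ as in Lemma 2. Choose a Borel subgroup $TU$, with opposite unipotent radical $\overline U$ and half-sum of positive roots $\rho$. Put $T^+=T(F)\cap I^+$ and $W_1=N_G(T)(F)/T^+$. Then
$$G(F)=\bigsqcup_{w\in W_1}U(F)wI^+=\bigsqcup_{w\in W_1}I^+wI^+ .$$

Let $J=L(\mathbb T(\mathbb F_q))\subset I/I^+$. It is the kernel of the surjective norm map $\mathbb T(\mathbb F_q)\to\mathbb T(\mathbb F_p)$. Let $e_J\in\mathcal H(G(F),I^+)$ be the idempotent of its preimage in $I$.

On $P[1/p]$ consider the sheaf $\mathcal K=\delta^*L_*\overline{\mathbb Q}_\ell$. Define
$$\tau(g)=\mathrm{tr}^{ss}\big(\mathrm{Frob}_q\mid(R\Psi\mathcal K)_{gI^+}\big)\quad\text{for }gI^+\in P(\mathbb F_q),$$
and $\tau(g)=0$ otherwise. By (3) and the invariance of $\delta$, we have $\tau\in\mathcal H(G(F),I^+)$. We first prove
$$\tau=f_\mu*e_J.\tag{5}$$
We use constant terms, as in [HRi]. We do not need to know in advance that $\tau$ is central.

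### 6.1. The spectral side

For $\lambda\in X_*(T)$ in the class $\mu$, let $E_\lambda$ be its field of definition over $EF$. Let $\Omega$ be a set of representatives for those Galois orbits with $E_\lambda/EF$ totally ramified. For $\lambda\in\Omega$, choose a uniformizer $\varpi$ of $E_\lambda$ and put $t_\lambda=\mathrm{Nm}_\lambda(\varpi)$.

Under the pinned action, $W_{E_\lambda}$ acts trivially on the $\lambda$-weight line of $r_\mu$. Indeed, it fixes the highest weight vector, and it fixes the Tits lift of the shortest Weyl element taking $\mu$ to $\lambda$. The Langlands correspondence for tori now gives
$$r_\mu\circ\varphi_\omega|_{W_{EF}}=\bigoplus_{\text{orbits}}\mathrm{Ind}_{W_{E_\lambda}}^{W_{EF}}(\omega\circ\mathrm{Nm}_\lambda).$$

For a character $\omega$ of $T(F)/T^+$, it follows that $f_\mu$ acts on $i(\omega)^{I^+}$ by $q^{d/2}\sum\omega(t_\lambda)$. The sum is over those $\lambda\in\Omega$ for which $\omega$ is trivial on $\bar\lambda(\mathbb F_q^\times)$. This is a regular Weyl-invariant function of $\omega$, so $f_\mu$ exists by the theory of the Bernstein centre. Its uniqueness follows from Lemma 5 below.

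Put $J_\lambda=J\cdot\bar\lambda(\mathbb F_q^\times)$. Then $f_\mu*e_J$ acts on each $\psi\in i(\omega)^{I^+}$ with
$$((f_\mu*e_J)\psi)(1)=q^{d/2}\sum_{\lambda\in\Omega,\ \omega|_{J_\lambda}=1}\omega(t_\lambda)\,\psi(1).\tag{6}$$

### 6.2. Constant terms determine a function

Choose a strictly dominant $F$-rational cocharacter $\nu$ of $T$ that is divisible by $|\mathbb T(\mathbb F_p)|$. For $u\in U(F)$, the loop $\nu([a])u\nu([a])^{-1}$ extends over the perfect affine line, with value $1$ at $a=0$.

For $f\in\mathcal H(G(F),I^+)$ and $w\in W_1$, put
$$c_f(w)=\sum_{g\in U(F)wI^+/I^+}f(g).$$
The next lemma adapts [HKP, Lemma 1.6.1].

**Lemma 5.** *If $(f\psi)(1)=0$ for all $\omega$ and all $\psi\in i(\omega)^{I^+}$, then $f=0$.*

*Proof.* We have $(f\psi)(1)=\mathrm{vol}(I^+)\sum_{w}c_f(w)\psi(w)$. Take $\psi$ supported on a single set $U(F)T(F)wI^+$ and vary $\omega$. Fourier inversion on $T(F)/T^+$ gives $c_f=0$.

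Suppose $f\ne0$. Among the $w$ with $f(w)\ne0$, choose one whose Schubert cell has maximal dimension. Let $u\in U(F)$ satisfy $f(uw)\ne0$. Contraction by $\nu$ puts $wI$ in the closure of the cell of $uwI$. By maximality, $uw\in IwI$.

So $u\in I^+t\,(wI^+w^{-1})$ for some $t\in T(F)\cap I$. The Iwahori factorizations of $I^+$ and $wI^+w^{-1}$ give $u\in U\,\overline U\,tT^+\,U$. Thus $\overline U\,tT^+$ meets $U$, which forces $t\in T^+$. Hence $f(uw)=f(w)$. So $c_f(w)$ is a positive integer multiple of $f(w)$, a contradiction. ∎

### 6.3. The constant terms of $\tau$

Fix $w\in W_1$. View $\eta=\nu-w^{-1}\nu$ as a cocharacter of $\mathbb T_{O_F}$, and let $\mathbb G_m$ act on $P$ by
$$a*\epsilon=\nu(a)\cdot\epsilon\cdot\eta(a).$$
Then $\delta(a*\epsilon)=\delta(\epsilon)\eta(a)$. By our choice of $\nu$, the cocharacter $\eta$ factors through $L$, so $\mathcal K$ is equivariant. The action is Zariski locally linearizable, since $P$ is affine over the normal projective scheme $M$.

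Let $P^0\xleftarrow{\alpha}P^+\xrightarrow{\beta}P$ be the fixed locus and the attractor. For locally linearizable actions and equivariant sheaves, Richarz's theorem [Ric, Thm. 3.3] gives a Galois-equivariant isomorphism
$$\alpha_!\beta^*R\Psi\mathcal K\cong R\Psi(\alpha_!\beta^*\mathcal K).$$

By (3), the action on the special fibre is
$$a*(uw'\breve K_1)=\big(\nu([a])u\nu([a])^{-1}\big)\,w'\breve K_1\cdot(w'^{-1}\nu-w^{-1}\nu)(a).$$
This has a limit at $a=0$ exactly when $w'^{-1}\nu=w^{-1}\nu$, and the limit is then $w'\breve K_1$. So the $\mathbb F_q$-points of $P$ attracted to $wI^+$ are exactly those in $U(F)wI^+/I^+$. There are none if $wI^+\notin P(\mathbb F_q)$.

The Lefschetz formula for semisimple traces [HN, §3] now gives
$$c_\tau(w)=\mathrm{tr}^{ss}\big(\mathrm{Frob}_q\mid R\Psi(\alpha_!\beta^*\mathcal K)_{wI^+}\big).\tag{7}$$

**Case $w\notin T(F)/T^+$.** Here $\eta\ne0$. Since the action scales $\delta$ by $\eta$, the generic fibre of $P^0$ is empty. Hence $c_\tau(w)=0$.

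**Case $w\in T(F)/T^+$.** Here $\eta=0$, and $\delta$ identifies $P[1/p]$ with $M[1/p]\times\mathbb T$, with trivial action on $\mathbb T$. The fixed points of the flag variety are the $z_\lambda$. The attractor of $z_\lambda$ is an affine space. Its dimension is the number of positive roots pairing to $1$ with $\lambda$, namely
$$d_\lambda=d/2+\langle\rho,\lambda\rangle.$$
So on the fibre over $z_\lambda$ we have $\alpha_!\beta^*\mathcal K=\mathcal K[-2d_\lambda](-d_\lambda)$.

Let $P_\lambda$ be the pullback of $P$ along $z_\lambda:\mathrm{Spec}\,O_{E_\lambda}\to M$. The map $\bigsqcup_{\text{orbits}}P_\lambda\to P^0$ is finite and is an isomorphism on generic fibres. We may therefore compute (7) on the schemes $P_\lambda$.

Only the orbits in $\Omega$ contribute $\mathbb F_q$-points. For $\lambda\in\Omega$, Lemma 2 shows that these points are $t_\lambda tI^+$ with $t\in\mathbb T(\mathbb F_q)$. By (2) and Lemma 2, such a point lifts to a section $\epsilon\in P_\lambda(O_{E_\lambda})$ with
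$$\delta(\epsilon)=\bar\lambda(-\varpi)\,[t].$$

Trivialize $P_\lambda$ by $\epsilon$ and pull back along the étale map $L$. The sheaf $\mathcal K$ then comes from $\mathrm{Spec}\,E_\lambda$. So its nearby cycles at this point are induced, from $E_\lambda$ to $EF$, from the permutation representation on $L^{-1}(\delta(\epsilon))$. The semisimple trace is the number of inertia orbits on this set that are fixed by Frobenius.

To count them, choose $\varpi_1$ with $\varpi_1^{q-1}=-\varpi$, and $t_0\in\mathbb T(k)$ with $L(t_0)=t$. Put $\mathrm N_r=\prod_{i=0}^{r-1}\mathrm{Fr}^i$. Since $\mathrm{Fr}^r\circ\bar\lambda=\bar\lambda^q$, the element
$$\mathrm N_r(\bar\lambda(\varpi_1))\,[t_0]$$
lies in $L^{-1}(\delta(\epsilon))$. Inertia moves it through the subgroup $\mathrm N_r\bar\lambda(\mathbb F_q^\times)$. An arithmetic Frobenius fixing $\varpi_1$ multiplies it by $\mathrm N_r(t)$. The count is therefore $[\mathbb T(\mathbb F_q):J_\lambda]$ if $t\in J_\lambda$, and $0$ otherwise.

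Combining the two cases gives
$$c_\tau=\sum_{\lambda\in\Omega}q^{d_\lambda}\,[\mathbb T(\mathbb F_q):J_\lambda]\;\mathbf 1_{t_\lambda J_\lambda}.$$

For $\psi\in i(\omega)^{I^+}$ and $t\in\mathbb T(\mathbb F_q)$, normalized induction gives $\psi(t_\lambda t)=q^{-\langle\rho,\lambda\rangle}\omega(t_\lambda t)\psi(1)$. Also $\mathrm{vol}(I^+)=|\mathbb T(\mathbb F_q)|^{-1}$. Hence $(\tau\psi)(1)$ equals the right side of (6). Lemma 5 proves (5).

### 6.4. Return to the Shimura variety

Let $x\in\mathcal S(\mathbb F_q)$. Choose a section $e_x$ of $\mathcal P_x$ over $O_F$, with Frobenius matrix $b_x$. It gives a point $\tilde x\in\widetilde{\mathcal S}(\mathbb F_q)$ with $m(\tilde x)=b_x^{-1}I$. It also gives a point $\epsilon_x=\iota^{-1}(n_{e_x})$ of $P_{\mathcal S}(\mathbb F_q)$.

We claim that $\epsilon_x$ corresponds to $b_x^{-1}I^+$ under the identification $P_{\mathcal S,x}=P_{m(\tilde x)}$ given by $\tilde x$.

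Lift $\tilde x$ to $\tilde z\in\widetilde{\mathcal S}(O_C)$, with image $z\in\mathcal S(O_C)$. The henselian local ring $A_{\inf}$ surjects onto $O_C\times_kW(k)$, and $\mathcal G$ is smooth. So $e_x$ lifts to a section $e$ of $\mathcal P_z$ with $\varphi^*e\bmod\xi=\tilde z$. Let $b$ be its Frobenius matrix.

Then $\mathrm{lt}_z(\epsilon_x)=\mathrm{pr}(b^{-1})^\sharp$, because $P_{\mathcal S}$ untilts $N$. By (I3) and (2), this also equals $\mathrm{lt}_{m(\tilde z)}(b_x^{-1}I^+)$. The injectivity of $\mathrm{lt}$ proves the claim.

Extend $\epsilon_x$ to a section $\epsilon$ on an étale neighbourhood $V$ of $x$ with residue field $\mathbb F_q$. The map $e\mapsto n_e$ is finite étale, and $e_x$ gives a rational point above $\iota(\epsilon_x)$. So we may refine $V$, keeping the residue field, until $\iota(\epsilon)=n_{e_0}$ for some $e_0$. By Proposition 4, after a further such refinement, $Q|_{V[1/p]}=L^{-1}(\delta(\epsilon))$.

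Write $\pi:\mathrm{Sh}_{K_1}\to\mathrm{Sh}_K$. Consider the étale map $V\times\mathbb T\to P_{\mathcal S}$ given by $t\mapsto\epsilon L(t)$. Along it, $\delta^*L_*\overline{\mathbb Q}_\ell$ becomes the pullback of $\pi_*\overline{\mathbb Q}_\ell$ from $V[1/p]$. Apply smooth base change to this map, to $V\times\mathbb T\to V$, and to
$$P_{\mathcal S}\leftarrow\widetilde{\mathcal S}\times_MP\to P.$$
We obtain an isomorphism of complexes of Galois modules
$$R\Psi(\pi_*\overline{\mathbb Q}_\ell)_x\cong(R\Psi\mathcal K)_{b_x^{-1}I^+}.$$

Nearby cycles commute with finite pushforward. So the left side of Theorem C equals $\tau(b_x^{-1})$.

Passing to contragredients gives $f_\mu(g^{-1})=f_{-\mu}(g)$. By (5),
$$\tau(b_x^{-1})=(f_{-\mu}*e_J)(b_x)=\int_If_{-\mu}\big(b_x\sigma(h)h^{-1}\big)\,dh .$$
The central function $f_{-\mu}$ is invariant under conjugation by $I$. So this integral equals $\int_If_{-\mu}(h^{-1}b_x\sigma(h))\,dh$. ∎
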